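\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}[1]{(#1)^{\boldsymbol\cdot}}

\begin{document}

\title[Non-radial stability of type II blow up]{The exact co-dimension of stability of type II blow up for the critical NLW on $\R^{3+1}$ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the type II blow up solutions of $\partial_t^2u-\Delta u=u^5$ on $\R^{3+1}$ with scaling parameter $\lambda(t)=t^{-1-\nu}$, for every $\nu>0$ and under perturbations without symmetry. In $H^s\times H^{s-1}$, $s>1+\frac\nu2$, the nearby data whose evolution stays close to such a solution up to the blow up time form a Lipschitz manifold. Its co-dimension is exactly $8$ for $\nu\le1$, and exactly $1+4\lceil\frac{1+\nu}2\rceil$ for $\nu>1$. The exponent $1+\frac\nu2$ cannot be lowered. The proof is carried out in physical space, and reduces the dynamics of the bubble to the Taylor expansion of the incoming wave at the singular point.
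\end{abstract}

\maketitle

\section{Introduction}

We consider real solutions of the focussing energy critical wave equation
\begin{equation}\label{eq:main}
\Box u:=\partial_t^2u-\Delta u=u^5,\qquad (t,x)\in\R^{3+1}.
\end{equation}
The energy $E(u)=\int(\frac12|\nabla_{t,x}u|^2-\frac16u^6)\,dx$ is conserved. A blow up solution is of \emph{type II} if $\nabla_{t,x}u$ remains bounded in $L^2$. In the radial case, such solutions form their singularity by concentrating the static solutions
\[
W_\lambda(x)=\lambda^{\frac12}W(\lambda x),\qquad W(x)=\big(1+\tfrac{|x|^2}{3}\big)^{-\frac12},
\]
see \cite{DKM}. The basic examples are due to Krieger, Schlag and Tataru \cite{KST} and to Krieger and Schlag \cite{KS}. For each $\nu>0$ they construct a radial solution $u_\nu$ on $(0,t_0]\times\R^3$ with $\|u_\nu-W_{\lambda(t)}\|_t\to0$ as $t\to0$, where $\lambda(t)=t^{-1-\nu}$ and
\[
\|w\|_t:=\|\nabla_{t,x}w(t)\|_{L^2(|x|<t)}+\|w(t)\|_{L^6(|x|<t)}.
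\]

These solutions are unstable \cite{KN}. They lie on the co-dimension one center-stable manifold of \cite{KNS}, but that result does not describe the dynamics on the manifold. Krieger \cite{K} showed that for \emph{small} $\nu$ the same blow up persists along a co-dimension three manifold of \emph{radial} perturbations of regularity $H^{\frac32+}$. We remove both restrictions, and determine the exact co-dimension and the regularity threshold.

Put $\cH^s=H^s(\R^3)\times H^{s-1}(\R^3)$. Let $u^f$ be the solution with data $(u_\nu,\partial_tu_\nu)(t_0)+f$, and define the \emph{local stable set}
\[
\Sigma_\delta=\big\{f:\ u^f\text{ exists on }(0,t_0]\times\R^3,\ \sup_{0<t\le t_0}\|u^f-u_\nu\|_t\le\delta\big\}.
\]
Throughout we write
\[
p=\frac{1+\nu}2,\qquad m(q)=1+q+3\max\{q,2\}.
\]

\begin{thm}\label{thm:main}
Let $\nu>0$, let $u_\nu$ be one of the solutions of \cite{KST}, \cite{KS} recalled in Section~\ref{sec:recall}, and let $s>1+\frac\nu2$. For every sufficiently small $\delta>0$ there is a space $\cG\subset C_c^\infty\times C_c^\infty$ of dimension $m(\lceil p\rceil)$ such that, near $0\in\cH^s$, the set $\Sigma_\delta$ coincides with the graph of a Lipschitz map from $\cG^\perp$ to $\cG$ which vanishes at $0$.

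If $\nu$ is not an odd integer, there is $\theta>0$ such that every $f$ on this graph satisfies
\begin{equation}\label{eq:conv}
\|u^f-W_{\lambda(t)}\|_t\lesssim t^\theta,\qquad\lambda(t)=t^{-1-\nu}.
\end{equation}
If $\nu$ is an odd integer, \eqref{eq:conv} holds on a Lipschitz graph of co-dimension $m(p+1)$ through $0$, contained in $\Sigma_\delta$.

In the radial class the same statements hold with $m(q)$ replaced by $1+q$.
\end{thm}

Thus in the setting of \cite{K} two conditions suffice, and two are necessary. The next result shows that Theorem~\ref{thm:main} fails for $s<1+\frac\nu2$.

\begin{thm}\label{thm:sharp}
With $s,\delta$ as above, there are $r>0$ and radial $f_n\in C_c^\infty\times C_c^\infty$, tending to zero in $\cH^{s'}$ for every $s'<1+\frac\nu2$, such that $f_n+f\notin\Sigma_\delta$ whenever $\|f\|_{\cH^s}\le r$.
\end{thm}

\begin{rem}
The co-dimension has the following explanation. Write the bubble as $a(a^4+\frac13|x-X|^2)^{-\frac12}$, so that $a=t^p$ and $X=0$ for $u_\nu$. To leading order, an incoming wave $\varphi$ moves it according to
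\begin{equation}\label{eq:heur}
\sqrt3\,a'=-\varphi(t,0),\qquad E(W)X''=4\pi\sqrt3\,a\,\nabla\varphi(t,0).
\end{equation}
A regular perturbation changes $\varphi$ essentially by a polynomial. Let $q=\lceil p\rceil$. To keep $a$ comparable to $t^p$, one must remove the modes $1,t,\dots,t^{q-1}$ from $a$. To keep $X=O(t^{2p})$, one must remove the modes $1$, $t$ and $t^{p+2+j}$, $0\le j\le q-3$, from each component of $X$. The negative eigenvalue of $-\Delta-5W^4$ gives the last condition.
\end{rem}

\begin{rem}
We do not treat the endpoint $s=1+\frac\nu2$, nor solutions whose bubble drifts away from that of $u_\nu$ by more than its own width.
\end{rem}

\subsection{Relation to other works}
The closest works are \cite{K} and its sequel \cite{BK} by Burzio and Krieger. Both concern radial perturbations and small $\nu$. Theorem~2.1 of \cite{BK} asserts that a single condition suffices to preserve the blow up time and rate. If the solutions there are understood to remain close to $u_\nu$, this is incompatible with Theorem~\ref{thm:main}. The second radial condition is the vanishing of $a$ at $t=0$ in \eqref{eq:heur}. We have not tried to locate the discrepancy in \cite{BK}, and we use nothing from that paper. For the corresponding question for wave maps, see \cite{KM}, \cite{KMS}.

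Several ingredients of the proof have precedents. The influence of the radiation on the blow up speed is studied in \cite{J}. The analysis at zero energy follows the pattern of Jensen and Kato \cite{JK}. Birman--Schwinger operators and $L^\infty_xL^2_t$ norms were used near $W$ by Beceanu \cite{Be}. The separation of near and far sources is in the spirit of inner--outer gluing, as in \cite{DMW}. Controlling kernel directions by conservation laws is also a known device, see for instance \cite{Ka}.

\subsection{Overview of the paper}
Sections~\ref{sec:recall} and~\ref{sec:lin} contain the norms and the linear estimates. In Section~\ref{sec:setup} we state the main estimate, Theorem~\ref{thm:tech}. It bounds the difference of two solutions on $[T,t_0]$ by the difference of their data and by $m(q)$ numbers observed near time $T$, uniformly in $T$. It is proved in Sections~\ref{sec:nonlin} and~\ref{sec:proof}. In Section~\ref{sec:unst} we show that none of these numbers is superfluous, and in Section~\ref{sec:end} we let $T\to0$.

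\section{The solutions $u_\nu$ and the function spaces}\label{sec:recall}

We use the following facts from \cite[Sections 1, 2]{KST} and \cite[Theorem 1.1 and Section 2]{KS}. The solution $u_\nu$ has regularity $H^{1+\frac\nu2-}$. The time $t_0$ is small, and the energy norm of $u_\nu$ outside the cone $|x|\le t$ is small. Inside the cone,
\[
u_\nu=W_{\lambda(t)}+v+e_\nu,\qquad\|(e_\nu,\partial_te_\nu)(t)\|_{\cH^{1+\frac\nu2-}}\lesssim t^{N_*}.
\]
Here $N_*$ is the large parameter of the construction, taken sufficiently large in terms of $\nu$. The radial function $v$ is a finite sum of explicit corrections. Their description in \cite[Section 2]{KS} shows that $v$ is smooth in the open cone, that each derivative of $v$ is polynomially bounded in $t^{-1}$ on $|x|\le\frac t2$, and that for $r=|x|$ and any $\kappa>0$,
\begin{equation}\label{eq:v}
|(t\partial_t)^j(r\partial_r)^lv|\lesssim t^{p-1}\,\frac rt\,\Big(1+\big(1-\frac rt\big)^{p-j-l-\kappa}\Big).
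\end{equation}

\subsection{Exponents and local theory}
Fix $r_1>12$ with $\frac54-\frac3{r_1}<1+\frac\nu4$, and put $c_0=\min\{1-\frac{12}{r_1},\frac\nu{20},\frac1{40}\}$. Choose $0<\theta<c_0/10$ so that $1+\frac\nu2+2\theta\le s$ and no integer other than $p$ lies within $3\theta$ of $p$. Set
\[
s_0=1+\tfrac\nu2-\theta,\qquad s_1=1+\tfrac\nu2+2\theta,\qquad\rho\in(\tfrac\nu2-2\theta,\tfrac\nu2-\theta)\setminus\mathbb Z.
\]
We use the standard local theory \cite{So}: persistence of $H^{s_0}$ regularity, smooth dependence on $f\in\cH^{s_0}$ on compact time intervals, and stability under bounded Strichartz norms. An $H^{s_0}$ solution lies locally in $L^4L^{r_1}$. Put four factors in this space and one in $L^\infty H^{s_0}$. The fractional Leibniz rule and Sobolev embedding then give, locally in space and time,
\begin{equation}\label{eq:smoothing}
\|(u^f)^5-(u^{\tilde f})^5\|_{L^1H^{s_1-1}}\le C\|f-\tilde f\|_{\cH^{s_0}},
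\end{equation}
because $s_1-1\le s_0-\frac{12}{r_1}$. In the same way, the linearisation at $u_\nu$ propagates $H^{s_1}$ regularity.

Only the cone needs attention. Indeed, suppose that $f$ is small and that $\|u^f-u_\nu\|_t$ stays small. By conservation of energy and continuity in $t$, the energy norm of $u^f$ on $|x|\ge\frac t2$ stays small. The small data theory and finite speed of propagation then control $u^f$ outside the cone.

\subsection{Rescaling and norms}
Let $Q_{a,X}=a(a^4+\frac13|x-X|^2)^{-\frac12}$, so that $\int Q_{a,X}^5\,dx=4\pi\sqrt3\,a$. After applying the scaling symmetry, we may assume that $t_0\ge10$ and that the bubble of $u_\nu$ is
\[
Q_*=Q_{a_*,0},\qquad a_*(t)=\eta_0t^p,\qquad\mu(t):=a_*(t)^2,
\]
with $\eta_0$ as small as we please. We first fix a small $\delta_0>0$. We then take $\eta_0$ so small that each positive power of $\eta_0$ occurring below is at most $\delta_0$. Implicit constants do not depend on $\delta_0$, $\eta_0$, or the parameters $\sigma$, $T$ below. The letter $c$ denotes small positive constants.

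For $0<\sigma\le1$, \emph{on the slab $\sigma$} means that we replace solutions by $\sigma^{\frac12}u(\sigma t,\sigma x)$, rescale sources accordingly, and work on $\Omega=\{1\le t\le2,\ |x|\le t\}$. There the bubble is comparable to
\[
\omega(x)=\frac\eta{\eta^2+|x|},\qquad\eta=\eta(\sigma):=\eta_0\sigma^{\frac\nu2}.
\]
We use the spaces
\begin{gather*}
\cS=L^\infty_t(\dot H^1\cap L^6)\cap L^4_tL^{12}_x,\qquad\|g\|_\cL=\eta^{-1}\|\omega^2g\|_{L^2_{t,x}},\\
\|g\|_\cX=\|g\|_\cS+\|g_t\|_{L^\infty L^2}+\|g\|_{L^\infty_xL^2_t},\qquad\cY=(L^1L^2\cap L^\infty L^{\frac65})+\omega^4\cL.
\end{gather*}
When the bubble is rescaled to unit size, these norms become independent of $\eta$. Note that $\|g\|_\cL\lesssim\|g\|_{L^\infty_xL^2_t}$.

We measure regularity by time translations only. For a space $Z$ of functions on $\Omega$ or on $[1,2]$, set
\[
\|g\|_{[Z]}=\big\|h\mapsto g(\cdot+h)\big\|_{C^\rho([0,1];Z)}.
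\]
All operations below are composed of bounded multilinear maps, smooth functions of time and of the modulation parameters, and operators commuting with time translations. By the Leibniz and chain rules, a bound for such an operation in the spaces $Z$ implies the same bound in the spaces $[Z]$. We therefore often display only the former. Since $\rho<s_0-1$, the local theory controls all these norms on any fixed slab.

\begin{lem}\label{lem:back}
On every slab,
\[
\|u_\nu-Q_*\|_{[\cS]}+\|\partial_tu_\nu\|_{[L^\infty L^2]}\lesssim\eta,\qquad\|u_\nu-Q_*\|_{[\cL]}\lesssim\eta^2.
\]
\end{lem}

\begin{proof}
For $\partial_tQ_*$ and $v$ the bounds follow from $|\partial_t^jQ_*|\lesssim\omega$ and \eqref{eq:v}. Here we use $\|\,|x|\,\|_\cL\lesssim\eta$, the radial Sobolev inequality near the boundary of the cone, and the fact that the translates of $(t-r)^{p-1-\kappa}$ are $C^\rho$ in $L^2$ when $\rho<\frac\nu2-\kappa$.

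The $\cH^{s_0}$ norm of $u_\nu$ in the cone is $O(t^{-C})$, with $C$ independent of $N_*$. Apply the subcritical local theory on intervals of length $t^{C'}$. It bounds $u_\nu$, and hence $e_\nu$, by a fixed power of $t^{-1}$ in the norms of the lemma, even with a slightly larger $\rho$ and with $L^3L^{18}$ added to $\cS$. Interpolation with the bound $t^{N_*}$ in the energy norm finishes the proof.
\end{proof}

\section{Linear estimates}\label{sec:lin}

We solve toward decreasing $t$. The solution of $\Box w=F$ which vanishes for large $t$ is
\[
KF(t,x)=\int\frac{F(t+|x-y|,y)}{4\pi|x-y|}\,dy.
\]
Let $K_0=(-\Delta)^{-1}$, acting at fixed time. Inside the cone, $KF$ depends only on $F$ inside the cone.

The $\cX$ norm of a free wave is bounded by its energy, by the Strichartz estimates and Kirchhoff's formula. Moreover
\begin{equation}\label{eq:free}
\|KF\|_\cX\lesssim\|F\|_\cY.
\end{equation}
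For $F\in L^1L^2$ this is Minkowski's inequality. For $F\in\omega^4\cL$, the $L^\infty_xL^2_t$ bound is the Cauchy--Schwarz inequality, the energy bound is dual to free local energy decay \cite{So}, and the $L^4L^{12}$ bound then follows from \cite{CK}.

The next lemma expresses that a dipole radiates less than a monopole.

\begin{lem}\label{lem:dipole}
If $\partial_tH=G_0+\operatorname{div}G_1$, and these functions vanish for large $t$, then
\begin{multline*}
\|(K-K_0)H\|_{\cS\cap L^2_tL^\infty_x}+\|\partial_tKH-K_0\operatorname{div}G_1\|_{L^\infty L^2}\\
\lesssim\|G_0\|_{L^1_xL^2_t}+\|\partial_tG_1\|_{L^1_xL^2_t}.
\end{multline*}
\end{lem}

\begin{proof}
With $r=|x-y|$ we have
\begin{equation}\label{eq:A}
(K-K_0)H=\partial_t\mathcal AH,\qquad\mathcal AH(t,x)=\frac1{4\pi}\int\!\!\int_0^1H(t+\kappa r,y)\,d\kappa\,dy.
\end{equation}
Integrating by parts in $y$ gives
\[
(K-K_0)H=\frac1{4\pi}\int\!\!\int_0^1\big[G_0-\kappa\nabla_yr\cdot\partial_tG_1\big](t+\kappa r,y)\,d\kappa\,dy.
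\]
Fix $y$ and put $G=|G_0|+|\partial_tG_1|$. The inner integral is bounded by the maximal function of $G(\cdot,y)$ at $t$. Its gradient in $x$ is bounded by a multiple of $r^{-1}G(t+r,y)+r^{-2}\int_t^{t+r}G$, which lies in $L^2_x$ by Hardy's inequality. Integrating in $y$ gives the bounds in $L^2L^\infty$ and $L^\infty(\dot H^1\cap L^6)$, hence in $L^4L^{12}$. Finally,
\[
\partial_tKH-K_0\operatorname{div}G_1=KG_0+\operatorname{div}(K-K_0)G_1,
\]
and both terms obey the gradient bound just used.
\end{proof}

Let $V=5W^4$. The operator $-\Delta-V$ has exactly one negative eigenvalue $-k_d^2$, with a radial, exponentially decaying eigenfunction $\phi_d$. Its kernel in $\dot H^1$ is spanned by $e_0=\partial_aQ_{1,0}$ and $e_j=\partial_{X_j}Q_{1,0}$, $1\le j\le3$; see \cite{DM}. Choose $Z_0,\dots,Z_4\in C_c^\infty$ dual to $e_0,\dots,e_3,\phi_d$ for the $L^2$ pairing, with the same symmetries. With $k=\lceil\rho\rceil$ and $\mathsf Dw(\tau)=w(\tau+1)-w(\tau)$, put
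\[
\Pi w=w-\sum_{j=0}^3\langle w,Z_j\rangle e_j,\qquad\ell(w)=\int_0^1\langle\mathsf D^kw(\tau),Z_4\rangle\,d\tau.
\]
Let $\mathfrak h=L^2(V\,dx)$. For $\Lambda\ge k+1$, let $\|g\|_{\rho,\Lambda}$ be the $C^\rho([0,1])$ norm of $h\mapsto g(\cdot+\Lambda h)$ with values in $L^2((0,\infty);\mathfrak h)$, and similarly for scalar functions.

\begin{lem}\label{lem:static}
Suppose that $w\in L^2((0,\infty);\mathfrak h)$ vanishes for large $\tau$, and that $w-K[Vw]=g$ for $\tau>0$. Then
\[
\|\Pi w\|_{\rho,\Lambda}+\|\mathsf D\langle w,Z_0\rangle\|_{\rho,\Lambda}\lesssim\|g\|_{\rho,\Lambda}+\Lambda^\rho|\ell(w)|.
\]
\end{lem}

\begin{proof}
The norm is a rescaled $B^\rho_{2,\infty}$ norm on the half-line. We may thus extend $g$ to a compactly supported function on $\R$ of comparable norm, and extend $w$ by solving the equation. The Laplace transform $\int e^{\xi\tau}(\cdot)\,d\tau$ turns $KV$ into $A(\xi)=(\xi^2-\Delta)^{-1}V$. This is a continuous family of compact operators on $\mathfrak h$ for $\operatorname{Re}\xi\ge0$, symmetric for the bilinear form $(f,g)=\int fgV$. By the limiting absorption principle and the absence of positive eigenvalues \cite{Ag}, $A(\xi)\to0$ as $|\xi|\to\infty$, and $1-A(\xi)$ is invertible for $\xi\ne0,k_d$. At $k_d$ the inverse has a simple pole, whose residue has range spanned by $\phi_d$.

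Near $\xi=0$, the kernel $(e^{-\xi r}-1)/r$ is $O(\xi)$ and its gradient is $O(\xi^2)$. Since $Ve_j=-\partial_jW^5$ for $j\ge1$, we get
\[
(1-A(\xi))e_0=O(\xi),\qquad(1-A(\xi))e_j=O(\xi^2)
\]
in $\mathfrak h$. By dominated convergence,
\begin{gather*}
((1-A(\xi))e_0,e_0)=\tfrac{\xi}{4\pi}\big(\textstyle\int Ve_0\big)^2+o(\xi),\\
((1-A(\xi))e_j,e_j)=\xi^2\|e_j\|_{L^2}^2+o(\xi^2),
\end{gather*}
and $\int Ve_0=4\pi\sqrt3$. The Schur complement of $1-A(\xi)$ on $\ker(1-A(0))$ is diagonal by parity. Its entries differ from the above by $O(\xi^2)$ and $O(\xi^4)$ respectively. Therefore
\[
(1-A(\xi))^{-1}g=\sum_{j=0}^3c_je_j+O(\|g\|_{\mathfrak h}),\qquad|c_0|\lesssim|\xi|^{-1}\|g\|_{\mathfrak h}.
\]
It follows that $M(\xi)=\big(\Pi,(e^{-\xi}-1)\langle\cdot,Z_0\rangle\big)(1-A(\xi))^{-1}$ is bounded on the right half-plane away from $k_d$. Moving the contour to the imaginary axis, we obtain
\[
\big(\Pi w,\mathsf D\langle w,Z_0\rangle\big)=Mg+b\,(e^{-k_d\tau}\phi_d,0)
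\]
for some $b\in\R$. Here $M$ is a Fourier multiplier, which is bounded on $L^2$ and commutes with translations. Apply $\ell$ to the first component. As $\ell(\Pi w)=\ell(w)$ and $k>\rho$, we find $|b|\lesssim|\ell(w)|+\Lambda^{-\rho}\|g\|_{\rho,\Lambda}$. It remains to note that $\|e^{-k_d\tau}\phi_d\|_{\rho,\Lambda}\lesssim\Lambda^\rho$.
\end{proof}

\section{Setting up the perturbative problem}\label{sec:setup}

Fix an integer $q$, a weight $\gamma$ and a terminal time $T$ with
\begin{equation}\label{eq:qg}
-2\theta\le\gamma\le\theta,\qquad q-1<p+\gamma\le q,\qquad0<T\le10^{-4}/(q+2).
\end{equation}
Unless stated otherwise, a \emph{polynomial} is one in $(t,x)$ of degree at most $q-2$, and hence zero if $q=1$. We let $|P|$ be $\eta_0^{-1}$ times the largest modulus of a coefficient of $P$.

Let $u$ be a solution on $[T,t_0]$ which is close to $u_\nu$. For $T\le t\le3$ define $z=(\alpha,\beta)\in\R\times\R^3$ and
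\[
Q=Q_{a,X},\qquad a=a_*(1+\alpha),\qquad X=\mu\beta,
\]
by the implicit function theorem and the conditions
\begin{equation}\label{eq:orth}
\big\langle u-u_\nu-(Q-Q_*),Z_j(\cdot/\mu)\big\rangle=0,\qquad0\le j\le3.
\end{equation}
Then $|z(t)|\lesssim\|u-u_\nu\|_t$. Let $P$ be the $L^2$ projection of $u-u_\nu$ onto the polynomials on the region $\{1<t<2,\ \frac12<|x|<1\}$ of the slab $T$. Write
\[
u=Q+\Psi=U+P,\qquad\Psi=\psi+P,\qquad U=Q+\psi.
\]
We separate $P$ because, for large $\nu$, the smooth part of the perturbation is much larger than the radiation of $u_\nu$.

For two such solutions $u,\tilde u$, a dot denotes the difference of corresponding quantities, and $w=\dot u=u-\tilde u$. On the slab $\sigma$ put
\begin{gather*}
N^\alpha_\sigma=\|\dot\alpha\|_{[L^\infty]},\qquad N^\beta_\sigma=\|\dot\beta\|_{[L^\infty]},\\
N^{ax}_\sigma=\eta^{-1}\sup_{1\le t\le3}\big(|\dot P(t,0)|+|\nabla\dot P(t,0)|\big),\\
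N^{in}_\sigma=\eta^{-1}\|\dot\Psi\|_{[\cL]}+\|\dot\alpha_t\|_{[L^2]}+\eta^2\|\dot z_{tt}\|_{[L^2]},\\
N^{out}_\sigma=\eta^{-1}\|\dot\psi\|_{[\cS]}+\eta^{-1}\|(\eta^2+|x|)^{\frac14}\dot U_t\|_{[L^\infty L^2]},
\end{gather*}
and
\[
N_\gamma(u,\tilde u)=|\dot P|+\sup_{T\le\sigma\le1}\sigma^{-\gamma}\big(N^\alpha_\sigma+N^\beta_\sigma+N^{ax}_\sigma+N^{in}_\sigma+N^{out}_\sigma\big).
\]
In particular
\begin{equation}\label{eq:energy}
\|u-\tilde u\|_t\lesssim t^\gamma N_\gamma(u,\tilde u),\qquad T\le t\le1.
\end{equation}
We call $u=u^f$ \emph{$T$-admissible} if $N_0(u,u_\nu)<\delta_0$ and $\|f\|_{\cH^{s_0}}$ is sufficiently small in terms of $\eta_0$. The quantities observed at the terminal time are
\[
C_T(u)=\Big(\ell_T(u),\ (\alpha(jT))_{1\le j\le q},\ (\beta(jT))_{1\le j\le\max\{q,2\}}\Big)\in\R^{m(q)},
\]
where, with $\mu=\mu(T)$,
\[
\ell_T(u)=\eta(T)^{-1-2\rho}\,\ell\big(\mu^{\frac12}\Psi(T+\mu\tau,\mu y)\big).
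\]
These do not involve $P$. They are normalised so that
\begin{equation}\label{eq:obs}
|\dot C_{T'}|\lesssim(T')^\gamma N_\gamma(u,\tilde u)\qquad\text{for }T\le T'\le10^{-4}/(q+2).
\end{equation}

\begin{thm}\label{thm:tech}
Assume \eqref{eq:qg}. If $u=u^f$ and $\tilde u=u^{\tilde f}$ are $T$-admissible, then
\[
N_\gamma(u,\tilde u)\lesssim D+T^{-\gamma}|C_T(u)-C_T(\tilde u)|,\qquad D:=C(\eta_0)\|f-\tilde f\|_{\cH^{s_1}}.
\]
\end{thm}

In the next two sections $N=N_\gamma(u,\tilde u)$, which is finite. We record what admissibility gives on each slab. By Lemma~\ref{lem:back} and the Gagliardo--Nirenberg inequality,
\begin{equation}\label{eq:adm}
\begin{gathered}
\|z\|_{[L^\infty]}+\|\alpha_t\|_{[L^2]}+\eta\|z_t\|_{[L^4]}+\eta^{\frac43}\|z_t\|_{[L^\infty]}+\eta^2\|z_{tt}\|_{[L^2]}\lesssim\delta_0,\\
\|\Psi\|_{[\cL]}+\|\psi\|_{[\cL]}\lesssim\delta_0\eta,\qquad|P_0|\lesssim\delta_0\eta,\qquad|P_1|\lesssim\delta_0\eta_0\sigma^{\frac12}|x|,
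\end{gathered}
\end{equation}
where $P_0=P(t,0)$ and $P_1=P-P_0$. The differences obey \eqref{eq:adm} with $\sigma^\gamma N$ in place of $\delta_0$. Further,
\begin{gather}
\|\psi\|_{[\cS]}+\|(\eta^2+|x|)^{\frac14}U_t\|_{[L^\infty L^2]}\lesssim\eta,\label{eq:adm2}\\
|\dot Q|+(\eta^2+|x|)|\nabla\dot Q|\lesssim\omega\Big(|\dot\alpha|+\frac{\eta^2}{\eta^2+|x|}|\dot\beta|\Big).\label{eq:Qdot}
\end{gather}

\section{Nonlinear estimates and the incoming wave}\label{sec:nonlin}

Let $F=\df{u^5-P^5}$. On a slab, let $B=\{|x|\le\frac14\}$ and $V_*=5Q_*^4$, and write
\[
F=H+F_2,\qquad H=\df{Q^5}+1_BV_*\dot\Psi.
\]
The estimates below are unchanged if the time interval $[1,2]$ is replaced by $[\frac12,100]\cap[T/\sigma,\infty)$, for $\sigma\le10^{-3}$.

\begin{lem}\label{lem:F2}
On the slab $\sigma$ we have $\|F_2\|_{[\cY]}\lesssim\delta_0\eta\sigma^\gamma N$.
\end{lem}

\begin{proof}
We have
\[
F_2=\df{5(Q^4-1_BQ_*^4)\Psi+10Q^3\Psi^2+10Q^2\Psi^3+5Q\Psi^4+\Psi^5-P^5}.
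\]
The term $\df{(Q^4-Q_*^4)\Psi}$ is bounded in $\omega^4\cL$ by \eqref{eq:adm}, and $Q_*^4=O(\eta^4)$ outside $B$. For $2\le n\le5$ we have
\begin{equation}\label{eq:multi}
\|\omega^{5-n}g_1\cdots g_n\|_\cY\lesssim\|g_1\|_{\cS\cap\cL}\prod_{i\ge2}\|g_i\|_\cS.
\end{equation}
To see this, normalise $\|g_i\|_\cS=1$ for $i\ge2$, bound the product by $|g_1|(\omega^4+\sum_{i\ge2}g_i^4)$, and use $\cS\subset L^5L^{10}$.

Expand the remaining terms into monomials in $Q,\psi,P_0,P_1$. If a monomial contains $\psi$ or $P_0$, dotted or not, take that factor as $g_1$ in \eqref{eq:multi}. The other $g_i$ contribute at least one factor $\eta_0$. Otherwise the monomial is $Q^{5-n}P_1^n$ with $2\le n\le4$. Since $\omega|x|\le\eta$, its difference is pointwise $O(\eta_0\sigma^\gamma N\omega)$, and $\|\omega\|_{L^\infty L^2}\lesssim\eta$.
\end{proof}

Let $t_j=2^{-j}$, and choose $\zeta\in C_c^\infty(\frac12,2)$ with $\sum_j\zeta(t/t_j)=1$. For the slab $\sigma$ let $\vartheta=\sum_{t_j<50\sigma}\zeta(t/t_j)$. The next lemma describes all waves which originate at earlier scales.

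\begin{lem}\label{lem:far}
There is a polynomial $P'$ with $|P'|\lesssim D+\delta_0N$ such that, on every slab $\sigma\in[T,10^{-3}]$,
\begin{equation}\label{eq:rep}
w=P'+g+K[\vartheta F],\qquad\|g\|_{[\cX]}\lesssim\eta\sigma^\gamma(D+\delta_0N).
\end{equation}
\end{lem}

\begin{proof}
Put $\chi_0=\sum_{j\ge1}\zeta(t/t_j)$ and $F^j=\zeta(t/t_j)F$. For $t\ge T$ we have
\[
w=\varphi+K[\chi_0\df{P^5}]+\sum_{j\ge1}KF^j,
\]
where $\Box\varphi=(1-\chi_0)\df{u^5}$ with data $f-\tilde f$. Let $P'$ be the sum of the Taylor polynomials of degree $q-2$, at the origin, of the first two terms and of those $KF^j$ with $t_j\ge50T$.

\emph{(1) Bounds on $F^j$.} Let $t_j\ge50\sigma$. Work at scale $t_j$, and put $\kappa=\sigma/t_j$. On the slab $\sigma$, the function $KF^j$ depends only on $F^j$ in the shell $\{0\le t-|y|\le6\kappa\}$, where $|y|\ge\frac14$. Now $F$ is a sum of products of five factors of type $U$ or $P$. One factor is dotted, and at least one is of type $U$. On $|y|\ge\frac14$, measure each factor in $[\cS]$ and its time derivative in $[L^\infty L^2]$. The product of the five norms is then
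\[
\lesssim n_j:=\delta_0\,\eta(t_j)\,t_j^{\gamma+c}N.
\]
We claim that the translates of $F^j$ are
\begin{equation}\label{eq:shell}
\begin{aligned}
&O(n_j)\text{ in }C^\rho(L^1_yL^\infty_t)\text{ on }|y|\ge\tfrac14,\\
&O(\kappa^{c_0}n_j)\text{ in }C^\rho(L^1L^2)\text{ on the shell.}
\end{aligned}
\end{equation}
The first bound follows from $\|g\|_{L^5_yL^\infty_t}^5\lesssim\|g\|_{L^8_{t,y}}^4\|(g,g_t)\|_{L^2_{t,y}}$. For the second, mollify a factor in time at scale $\sqrt\kappa$. This shows that its $L^8_{t,y}$ norm on any translate of the shell gains $\kappa^{\min\{\rho/2,1/16\}}$. By interpolation with $L^4L^{12}$, its $L^5L^{10}$ norm there gains $\kappa^{c_0}$. Now use the product estimate $\|\prod_ig_i\|_{C^\rho}\lesssim\sum_i\|g_i\|_{C^\rho}\prod_{l\ne i}\|g_l\|_{C^0}$.

\emph{(2) Taylor expansion of $KF^j$.} Split $F^j=F^{lo}+F^{hi}$, where $F^{lo}=\int F^j(\cdot+\kappa h)\varrho(h)\,dh$ and $\varrho\in C_c^\infty(0,1)$ has integral one and vanishing moments of orders $1,\dots,k$. By \eqref{eq:shell} and the $L^1L^2$ case of \eqref{eq:free}, the norm of $KF^{hi}$ in $[\cX]$ on the slab $\sigma$ is $O(\kappa^{\rho+c_0}n_j)$.

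Next differentiate the formula for $K$, and use the first bound in \eqref{eq:shell}. Near the tip of the cone, the derivatives of $KF^{lo}$ of order $l$ are $O(n_j\max\{1,\kappa^{\rho-l}\})$. For $l<\rho$ they converge as $\kappa\to0$, with error $O(\kappa^{\rho-l}n_j)$, as one sees by summing over dyadic values of $\kappa$. Since $q-2<\rho$, the Taylor polynomial $P^j$ of $KF^j$ exists and has coefficients $O(n_j)$. On the slab $\sigma$ we get
\[
\|KF^j-P^j\|_{[\cX]}\lesssim\big(\kappa^{\rho+c_0}+\kappa^{\frac12+\min\{\rho,q-1\}}\big)n_j\lesssim\kappa^{\frac\nu2+\gamma}n_j.
\]
If instead $50T\le t_j<50\sigma$, then $\kappa\gtrsim1$ and $\|P^j\|_{[\cX]}\lesssim\kappa^{q-\frac32}n_j\lesssim\kappa^{\frac\nu2+\gamma}n_j$. In both cases the bound equals $\delta_0t_j^c\eta(\sigma)\sigma^\gamma N$, which is summable in $j$. Taking $\sigma=1$ in the second case also gives $|P^j|\lesssim\delta_0t_j^cN$.

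\emph{(3) The remaining terms.} By \eqref{eq:smoothing}, for $t\le\frac12$ the function $\varphi$ agrees in the cone with a free wave whose $\cH^{s_1}$ norm is at most $\eta_0D$. Split it at frequency $\sigma^{-1}$. The high part is $O(\sigma^{s_1-1}\eta_0D)$ in $[\cX]$. The low part is treated as in (2), using Bernstein's inequality and $s_1-\frac32>p-1+\gamma$. Finally, $K[\chi_0\df{P^5}]$ is smooth, with all derivatives $O(\eta_0^5N)$ near the tip.
\end{proof}

\section{Proof of Theorem~\ref{thm:tech}}\label{sec:proof}

Put $\cE=D+\delta_0N+T^{-\gamma}|\dot C_T|$. It suffices to prove $N\lesssim\cE$. For $\sigma\ge10^{-3}$ the local theory gives
\[
N^\alpha_\sigma+N^\beta_\sigma+N^{in}_\sigma\lesssim D,\qquad N^{ax}_\sigma+N^{out}_\sigma\lesssim D+|\dot P|.
\]
We therefore work on slabs $\sigma\le10^{-3}$. Since $\dot Q=K_0\df{Q^5}$, the identity \eqref{eq:rep} becomes
\begin{equation}\label{eq:BS}
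\dot\Psi=P'+g+K[\vartheta F_2]+(K-K_0)[\vartheta H]+K_0[1_BV_*\dot\Psi].
\end{equation}
We shall use the following consequence of the invertibility of generalised Vandermonde matrices.
\begin{itemize}
\item[$(*)$] Let $R(t)=\sum_{i=1}^nc_it^{b_i}$, with fixed distinct exponents $b_i\le b$. If $|R(jT)|\le AT^b$ for $1\le j\le n$, then $|c_i|\lesssim AT^{b-b_i}$. In particular, each term of $R$ is $O(At^b)$ for $t\ge T$.
\end{itemize}

\medskip
\textbf{Step 1}: \emph{The equation for the scale.} Pair \eqref{eq:BS} with
\[
\mathfrak m=\frac{1_BV_*\partial_aQ_*}{4\pi\sqrt3}.
\]
We have $|\mathfrak m|+|\mathfrak m_t|\lesssim\eta^{-1}\omega^5$, so this pairing maps $\cL$ into $L^2_t$. Up to errors $O(\eta^4)$, we also have $\int\mathfrak m=1$, $\int\mathfrak m_t=0$ and $4\pi\sqrt3K_0\mathfrak m=\partial_aQ_*$. Thus the last term of \eqref{eq:BS} cancels the left hand side, up to an acceptable error. By Lemmas~\ref{lem:F2} and~\ref{lem:far} and by \eqref{eq:A},
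\begin{equation}\label{eq:apair}
\langle\partial_t\mathcal A[\vartheta H],\mathfrak m\rangle=-P'(t,0)+O_{L^2_t}\big(\eta\sigma^\gamma(D+\delta_0N)\big).
\end{equation}
The functions $z$ and $\dot z$ are H\"older continuous, and $\int\df{Q^5}\,dx=4\pi\sqrt3\,\dot a$. Hence
\[
\mathcal A[\vartheta\df{Q^5}]=\sqrt3\,\dot a(t)+O\big((\eta^2+|x|)^c\eta\sigma^\gamma N\big).
\]
By the Cauchy--Schwarz inequality,
\[
|\mathcal A[\vartheta1_BV_*\dot\Psi]|\lesssim\int_B\omega^4|x-y|^{-\frac12}\|\dot\Psi(\cdot,y)\|_{L^2_t}\,dy\lesssim\eta^2\sigma^\gamma N.
\]
Integrate \eqref{eq:apair} in time, integrating by parts on the left, and sum over dyadic slabs starting from $T$. As $p+\gamma>0$, we obtain in the original variables
\begin{equation}\label{eq:aODE}
\sqrt3\,\dot a(t)=\mathrm{const}-\int_0^tP'(t',0)\,dt'+O\big(\eta_0t^{p+\gamma}(D+\delta_0N)\big).
\end{equation}
The main term has degree at most $q-1$ in $t$. By $(*)$ and the terminal values of $\dot\alpha$,
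\begin{equation}\label{eq:step1}
|\dot\alpha(t)|\lesssim t^\gamma\cE\quad(T\le t\le3),\qquad|P'(t,0)|+\|P'\|_{[\cL]}\lesssim\eta\sigma^\gamma\cE\quad\text{on each slab.}
\end{equation}

\medskip
\textbf{Step 2}: \emph{Second derivatives of the parameters.} Let $\tilde Z=\mu^{-\frac52}(Z_j(x/\mu))_{0\le j\le3}$ and $\Theta(z)=\langle Q,\tilde Z\rangle$. Then $\Theta$ is a fixed smooth map with $\Theta'(0)=\mathrm{Id}$, and $\df{\Theta(z)}=\langle w,\tilde Z\rangle$ by \eqref{eq:orth}. Hence
\[
\partial_t^2\df{\Theta(z)}=\langle\dot\Psi,\Delta\tilde Z+V_*\tilde Z\rangle+\langle F_2+\df{P^5},\tilde Z\rangle+2\langle w_t,\tilde Z_t\rangle+\langle w,\tilde Z_{tt}\rangle.
\]
Pairing with $\eta^3\tilde Z$ maps $\cY$ into $L^2_t$; at the unit scale this is the inclusion $L^1\cap L^\infty\subset L^2$. Also $\|\tilde Z_t\|_{L^2}\lesssim\eta^{-2}$ and $\|w_t\|_{L^2}\lesssim\eta_0^{1/2}\sigma^\gamma N$. Using \eqref{eq:adm} on the left hand side, we conclude that
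\begin{equation}\label{eq:ztt}
\eta^2\dot z_{tt}=\eta^2\langle\dot\Psi,\Delta\tilde Z+V_*\tilde Z\rangle+O_{[L^2]}(\delta_0\sigma^\gamma N).
\end{equation}
The first term on the right is bounded in $L^2$ by $C\eta^{-1}\|1_B\dot\Psi\|_\cL$, also after multiplication of both by a function of $t$.

\medskip
\textbf{Step 3}: \emph{The inner norm.} By the fundamental theorem of calculus along the segment from $\tilde z$ to $z$,
\[
\df{Q^5}=\dot\alpha H_0+\eta^2\operatorname{div}(\dot\beta H_1).
\]
Here $H_0,H_1$ are averages of functions $h(t,\alpha(t),x-\mu\beta(t))$, where $h$ and its derivatives under $\partial_t,\partial_\alpha,\eta^2\nabla_x$ are $O(\omega^5)$. Note that $\int\omega^5\approx\eta$.

Multiply an expression of this form by a cutoff $\chi(t)$, and write its time derivative as $G_0+\operatorname{div}G_1$. We put into $G_0$ the terms in which the derivative falls on $\chi\dot\alpha$, or on the first two arguments of $h$ in $H_0$. All other terms are divergences. Apart from $\eta^2\chi\dot\beta_{tt}H_1$, the function $\partial_tG_1$ is bounded by
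\[
C_\chi\eta^2\omega^5\big[|\dot z_t|(1+|z_t|)+|\dot z|(1+|z_t|^2+|z_{tt}|)\big],
\]
with $z$ ranging over the segment. So if $H_0,H_1=O(c_H\omega^5)$ near the support of $\chi$, then \eqref{eq:adm} gives
\begin{multline}\label{eq:G}
\eta^{-1}\big(\|G_0\|_{L^1_xL^2_t}+\|\partial_tG_1\|_{L^1_xL^2_t}\big)\\
\lesssim c_H\big(\|\chi\dot\alpha_t\|_{L^2}+\eta^2\|\chi\dot\beta_{tt}\|_{L^2}\big)+C_\chi\big(\|\dot\alpha\|_{L^\infty}+\delta_0\sigma^\gamma N\big).
\end{multline}
The point is that $\dot\beta$ itself enters only with a small factor.

Let $\eps$ be a small constant, to be fixed before $\delta_0$. Cover $[1,3]$ by intervals on which cutoffs $\chi$, adapted to windows of length $O(\eps)$, equal one. We arrange that each $\chi$ is identically $0$ or identically $1$ on $[T/\sigma,T/\sigma+c\eps]$. Let $Q_0,V_0,\mu_0$ be the values of $Q_*,V_*,\mu$ at one time in the window. In the second case we take this time to be $T/\sigma$.

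In this step translations are by $\eps h$, $0\le h\le1$. This changes the norms only by factors $C_\eps$. With this convention $\chi$ has norm $O(1)$, and $(V_*-V_0)/\omega^4$ has norm $O(\eps)$ on the window. Put
\begin{gather*}
I_\chi=\eta^{-1}\|\chi1_B\dot\Psi\|_{[\cL]}+\|\chi\dot\alpha_t\|_{[L^2]}+\eta^2\|\chi\dot z_{tt}\|_{[L^2]},\\
\cE'=\cE+\sup_{\sigma'}(\sigma')^{-\gamma}N^\alpha_{\sigma'},\\
q_0=\dot a\,\partial_aQ_0+\dot X\cdot\partial_XQ_0,\qquad w_0=\chi(1_B\dot\Psi+q_0).
\end{gather*}
Since $q_0=K_0[V_0q_0]$, the function $g_0=w_0-K[V_0w_0]$ equals
\[
\chi1_B\dot\Psi-K[\chi1_BV_0\dot\Psi]-(K-K_0)[\chi V_0q_0].
\]
We estimate it in $[\cL]$ on $\{t\ge T/\sigma\}\times\R^3$. Outside $B$ it is $O(C_\eps\eta\sigma^\gamma N)$ in $L^\infty_xL^2_t$, and the weight in $\cL$ gains a factor $\eta$ there. On $B$, by \eqref{eq:BS},
\begin{multline*}
g_0=\chi\big(P'+g+K[\vartheta F_2]\big)+\big(\chi K[\vartheta H]-K[\chi H]\big)\\
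+K[\chi1_B(V_*-V_0)\dot\Psi]+(K-K_0)\big[\chi(\df{Q^5}-V_0q_0)\big].
\end{multline*}
The first term is $O(C_\eps\eta\sigma^\gamma\cE)$, by \eqref{eq:step1} and Section~\ref{sec:nonlin}.

The second term has the smooth bounded kernel $(\chi(t)-\chi(t+r))/(4\pi r)$. We integrate by parts in the divergence term of $H$, and use $\|V_*\dot\Psi\|_{L^1_xL^2_t}\lesssim\eta^2\|\dot\Psi\|_\cL$. This bounds it in $L^\infty_xL^2_t$ by $C_\eps\eta(\|\dot\alpha\|_{L^\infty}+\eta\sigma^\gamma N)$.

The third term is $O(\eps\eta I_\chi)$. To the fourth we apply Lemma~\ref{lem:dipole} and \eqref{eq:G}, with $c_H=\eps+\delta_0$. Altogether
\[
\eta^{-1}\|g_0\|_{[\cL]}\lesssim\eps I_\chi+C_\eps\sigma^\gamma\cE'.
\]

Now apply Lemma~\ref{lem:static} to $w_0$, in the variables $((t-T/\sigma)/\mu_0,x/\mu_0)$ and with $\Lambda=\eps/\mu_0$. The term $\Lambda^\rho|\ell(w_0)|$ is zero, or else it is $O(\eta|\dot\ell_T|)$ and $\sigma\approx T$. By \eqref{eq:orth} and $\mu/\mu_0=1+O(\eps)$, the pairings of $\chi\dot\Psi$ with the frozen $Z_0,\dots,Z_3$ are $O(\eps\eta I_\chi)$. So the lemma controls $\chi1_B\dot\Psi$, and the difference of $\chi\dot a$ over the step $\mu_0$. Then \eqref{eq:ztt} controls $\chi\dot z_{tt}$. The inequality $\|y'\|_{L^2}\lesssim\|\mathsf Dy\|_{L^2}+\|y''\|_{L^2}$, applied to $y=\chi\dot a/\sqrt{\mu_0}$ in the frozen variables, controls $\chi\dot\alpha_t$. The result is
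\[
I_\chi\lesssim\eps I_\chi+C_\eps\sigma^\gamma\cE'.
\]
Fix $\eps$ small, absorb the first term, and sum over the windows. The part of $\dot\Psi$ outside $B$ contributes $O(\eta_0\sigma^\gamma N)$ to $N^{in}_\sigma$. Thus $N^{in}_\sigma\lesssim\sigma^\gamma\cE'$.

A bound for $\dot\alpha_t$ in $[L^2]$ gives $\dot\alpha$ almost half a derivative more than $C^\rho$. By interpolation, $N^\alpha_\sigma\le\kappa N^{in}_\sigma+C_\kappa\sup_{[1,3]}|\dot\alpha|$ for every $\kappa>0$. With \eqref{eq:step1}, we conclude that
\begin{equation}\label{eq:step3}
N^\alpha_\sigma+N^{in}_\sigma\lesssim\sigma^\gamma\cE.
\end{equation}

\medskip
\textbf{Step 4}: \emph{The outer norm.} We have
\[
w-P'-\dot Q=g+(K-K_0)[\vartheta\df{Q^5}]+K[\vartheta(1_BV_*\dot\Psi+F_2)].
\]
By \eqref{eq:free}, Lemma~\ref{lem:dipole}, \eqref{eq:G} with $\chi=\vartheta$, and \eqref{eq:step3}, this is $O(\eta\sigma^\gamma\cE)$ in $[\cS]$. The same bound holds for $\partial_t(w-P')-K_0\operatorname{div}G_1$ in $[L^\infty L^2]$. By \eqref{eq:adm} we have $|G_1|\lesssim\eta^{\frac23}\sigma^\gamma N\omega^5$, and hence
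\[
|K_0\operatorname{div}G_1|\lesssim\frac{\eta^{\frac53}\sigma^\gamma N}{(\eta^2+|x|)^2},\qquad\|(\eta^2+|x|)^{\frac14}K_0\operatorname{div}G_1\|_{L^2}\lesssim\eta^{\frac76}\sigma^\gamma N.
\]
This is the desired bound for $N^{out}_\sigma$, with $P'$ in place of $\dot P$.

By definition, $\dot P-P'$ is the projection of $w-P'$ on the slab $T$. By the above and \eqref{eq:Qdot}, its coefficients there are $O(\eta(T)T^\gamma\cE)$. As $q-\frac32<\frac\nu2+\gamma$, its coefficients on any slab $\sigma\ge T$ are $O(\eta\sigma^\gamma\cE)$. Therefore
\begin{equation}\label{eq:step4}
|\dot P|\lesssim\cE,\qquad N^{out}_\sigma+\eta^{-1}|\dot P(t,0)|+\eta^{-1}|\nabla(\dot P-P')(t,0)|\lesssim\sigma^\gamma\cE.
\end{equation}

\medskip
\textbf{Step 5}: \emph{The equation for the centre.} We have $\Box U=U^5+\mathfrak f$, where
\begin{gather*}
\mathfrak f=\partial_UG(U,P)+e_P,\qquad e_P=P^5-\Box P,\\
G=U^5P+\tfrac52U^4P^2+\tfrac{10}3U^3P^3+\tfrac52U^2P^4.
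\end{gather*}
The function $e_P$ lies in a fixed finite dimensional space, and it equals $\Box U-(u^5-P^5)$. Testing in the region $\frac12<|x|<1$ gives $e_P=O(\eta)$ and $\dot e_P=O(\eta\sigma^\gamma\cE)$, with all derivatives.

Let $\bar\chi$ be a smooth function of $|x|/t$, equal to $1$ for $|x|\le\frac t4$ and to $0$ for $|x|\ge\frac t2$. Introduce the localised centre of energy and momentum
\[
M=\int\bar\chi\,x\big(\tfrac12|\nabla_{t,x}U|^2-\tfrac16U^6\big)\,dx,\qquad J=\int\bar\chi\,U_t\nabla U\,dx,
\]
and define $R_0,R_1,R_2$ by
\begin{equation}\label{eq:MJ}
M=E(W)X+R_0,\qquad M_t=-J+R_1,\qquad J_t=-4\pi\sqrt3\,a\nabla P(t,0)+R_2.
\end{equation}
We claim that
\begin{equation}\label{eq:R}
\|\dot R_0\|_{[L^\infty]}+\|\dot R_1\|_{[L^1]}+\|\dot R_2\|_{[L^1]}\lesssim\eta^2\sigma^\gamma\cE.
\end{equation}
We use \eqref{eq:adm2}, \eqref{eq:Qdot}, \eqref{eq:step3} and \eqref{eq:step4}. When a term carries an extra power of $\eta_0$, it suffices to bound its difference in terms of $N$.

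\emph{The term $R_0$.} The static energy density of $Q$ is radial about $X$, and it is $O(\eta^2|x|^{-4})$ for $|x|\gtrsim1$. Its contribution to $M$ is thus $E(W)X$ plus $\eta^4$ times a smooth function of $(t,z)$.

Since $\Delta Q+Q^5=0$, the term linear in $\psi$ is $-\int\psi\,\nabla(\bar\chi x)\cdot\nabla Q$. Its difference is acceptable, because
\[
\|\nabla Q\|_{L^{6/5}}\lesssim\eta,\qquad\|\nabla\dot Q\|_{L^{6/5}}\lesssim\eta|\dot\alpha|+\eta^2|\dot\beta|.
\]
The term $\frac12\int\bar\chi x(|\nabla\psi|^2+U_t^2)$ is handled by \eqref{eq:step4}. The remaining terms are bounded by $\int|x|\omega^{6-n}|\psi|^n\lesssim\eta^3$, $2\le n\le6$.

\emph{The terms $R_1$ and $R_2$.} The local conservation laws express them as flux terms, which contain a derivative of $\bar\chi$, plus
\[
\int\bar\chi\,x\,\mathfrak f\,U_t\qquad\text{and}\qquad\int\bar\chi\,\mathfrak f\,\nabla U+4\pi\sqrt3\,a\nabla P(t,0)
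\]
respectively. The flux terms are at least quadratic in $U$, and are supported in $|x|\approx1$. There $U=O(\eta)$ and $\dot U=O(\eta\sigma^\gamma\cE)$ in the energy norm, so they are acceptable. The contributions of $e_P$ are acceptable, because $\|\nabla U\|_{L^1}\lesssim\eta$ and $\|\nabla\dot U\|_{L^1}\lesssim\eta\sigma^\gamma\cE$.

For the rest of $R_1$ we use $\|\,|x|^{\frac34}\partial_UG\|_{L^2_{t,x}}\lesssim\eta_0^{1/2}\eta$. This follows from $|P|\lesssim\eta+\eta_0|x|$ and $\cS\subset L^8_{t,x}$.

For the rest of $R_2$ write $\partial_UG\,\nabla U=\nabla[G(U,P)]-\partial_PG\,\nabla P$. The first part gives another flux term. In the second part $\nabla P=O(\eta_0\sigma^{\frac12})$ and $\|\partial_PG-Q^5\|_{L^1_x}\lesssim\eta^2$. Moreover
\[
\int\bar\chi\,Q^5\nabla P\,dx=4\pi\sqrt3\,a\nabla P(t,0)+O(\eta_0\sigma^{\frac12}\eta^3).
\]
This proves \eqref{eq:R}.

By admissibility, \eqref{eq:step3} and \eqref{eq:step4}, we have $\df{a\nabla P}(t,0)=a_*\nabla P'(t,0)+O(\eta^2\sigma^\gamma\cE)$. Now return to the original variables, noting that $M$ scales as a length and that $J$ is invariant. Integrate the difference of \eqref{eq:MJ} twice, starting from $T$. Since $\nu+\gamma>0$,
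\begin{equation}\label{eq:XODE}
E(W)\dot X=\Xi+O(\eta_0^2t^{2p+\gamma}\cE),\qquad\Xi''=4\pi\sqrt3\,a_*\nabla P'(t,0).
\end{equation}
The error bound also holds in $[L^\infty]$ on each slab, because the primitive of a function in $[L^1]$ is $C^\rho$. Each component of $\Xi$ is a combination of the $\max\{q,2\}$ powers $1$, $t$ and $t^{p+2+j}$, $0\le j\le q-3$. All these exponents are less than $2p+\gamma$. By $(*)$, the terminal values of $\dot\beta$, and \eqref{eq:step4}, we get $N^\beta_\sigma+N^{ax}_\sigma\lesssim\sigma^\gamma\cE$.

We have shown $N\lesssim\cE$. Theorem~\ref{thm:tech} follows by taking $\delta_0$ small.\qed

\section{The unstable directions}\label{sec:unst}

We begin with the exponentially growing mode. Put
\[
b_w(t)=\mu^{-\frac52}\int_{|x|<t}(k_dw-\mu w_t)(t,x)\,\phi_d(x/\mu)\,dx,\qquad\mu=\mu(t).
\]
Fix $C_0$ so large that the mode $e^{-k_dt}\phi_d$ of the static linearisation at $W$ satisfies the analogue of $\|w\|_t\le\frac14C_0|b_w(t)|$ on $\R^3$.

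\begin{lem}\label{lem:cone}
Let $w$ be the difference of two solutions which are $O(\delta_0)$-close to $u_\nu$ in $\|\cdot\|_t$ on $[T,t_1]$, where $2T\le t_1\le1$. Suppose that $0<\|w\|_{t_1}\le C_0|b_w(t_1)|$. Then for $T\le t\le t_1$,
\[
\|w\|_t\lesssim|b_w(t)|,\qquad|b_w(t)|\gtrsim|b_w(t_1)|\exp\Big(c\int_t^{t_1}\frac{dt'}{\mu(t')}\Big),
\]
and $\dot\ell_T\ne0$. The same holds for solutions of the linearisation at $u_\nu$.
\end{lem}

\begin{proof}
Rescale so that $\mu(t_1)=1$, put $\tau=t_1-t$, and extend the data from the ball to $\R^3$. Under the static linearised flow, the solution is a fixed multiple of $b_w(t_1)e^{k_d\tau}\phi_d$, plus a remainder of energy norm $O(\langle\tau\rangle\|w\|_{t_1})$. Indeed, on $\phi_d^\perp$ the conserved energy controls everything except the coefficients of $e_0,\dots,e_3$, and these grow at most linearly.

Fix a large $L$. For $\tau\le3L$ both solutions are $O_L(\delta_0)$-close to $W$ in $L^4L^{12}$ inside the cone. So $w$ differs from the static solution by $O_L(\delta_0)\|w\|_{t_1}$. At $\tau=L$ the hypothesis therefore holds again, and $|b_w|$ has at least doubled. Iteration gives the two inequalities.

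For the last assertion, start the final step between $L$ and $3L$ units of time before $T$. On the last $k+1$ units, $w$ is then a nonzero multiple of the growing mode, up to a small relative error. The functional $\ell$ does not vanish on this mode. Since $Z_4$ annihilates $e_0,\dots,e_3$, the contribution of $\dot Q$ to $\dot\ell_T$ has relative size $O(\delta_0)$.
\end{proof}

In the rest of this section, $(q,\gamma)$ is either $(\lceil p\rceil,-\theta)$ or $(\lfloor p\rfloor+1,\theta)$. Let $C_T'$ be the derivative of $f\mapsto C_T(u^f)$ at $f=0$.

\begin{lem}\label{lem:modes}
There is a space $\cG\subset\cH^{s_1}$ of dimension $m(q)$ such that $\sup_TT^{-\gamma}|C_T'f|=\infty$ for every nonzero $f\in\cG$.
\end{lem}

\begin{proof}
We excite the modes by sources. Take a nonzero $\zeta_1\ge0$ in $C_c^\infty(10^{-5},10^{-4})$, and a smooth $\chi_1(t)$ which equals $1$ for $t\le10^{-5}$ and $0$ for $t\ge10^{-4}$. Let
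\[
\pi_j=\frac{(t+|x|)^{j+1}-(t-|x|)^{j+1}}{2(j+1)|x|}.
\]
This is a polynomial free wave of degree $j$, with $\pi_j(t,0)=t^j$. Consider the $m(q)-1$ functions
\begin{align*}
\text{(i)}\quad&\zeta_1(t),\qquad\chi_1\pi_j\quad(0\le j\le q-2),\\
\text{(ii)}\quad&x_i\zeta_1(t),\qquad x_it\zeta_1(t),\qquad\chi_1\partial_i\pi_{j+2}\quad(0\le j\le q-3),\qquad1\le i\le3.
\end{align*}
Let $\varphi_1$ be $\eta_0$ times their combination with coefficient vector $d$. With $t_*=5\cdot10^{-4}$ and $\mu_*=\mu(t_*)$, let
\[
S_0=\mu_*^{-\frac52}\zeta_1\big((t-t_*)/\mu_*\big)Z_4(x/\mu_*).
\]
Solve
\begin{equation}\label{eq:source}
\Box w=5u_\nu^4w+\Box\varphi_1+d_0S_0,\qquad w=0\ \text{ for }t\ge6\cdot10^{-4},
\end{equation}
with the source cut off smoothly far outside the cone. For $t\le10^{-5}$ the source vanishes in the cone. Continue the data of $w$ at $t=10^{-5}$ up to $t_0$ by the homogeneous linearised equation. This defines a linear map $(d_0,d)\mapsto f\in\cH^{s_1}$, and we let $\cG$ be its range. Assume that $\sup_TT^{-\gamma}|C_T'f|<\infty$. We must show that $(d_0,d)=0$.

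Put $\gamma'=\gamma-\frac\theta2$, which also satisfies \eqref{eq:qg}. We repeat Sections~\ref{sec:nonlin} and~\ref{sec:proof} for \eqref{eq:source}, with weight $\gamma'$ and with dots denoting linearisation at $u_\nu$. We define $\dot P$ by projecting $w-\varphi_1$. We replace $\dot P$, $P'$, $|\dot P|$ by $\dot P+\varphi_1$, $P'+\varphi_1$, $|\dot P|+|d|$. We include $d_0S_0$ in $F_2$ and in $\dot{\mathfrak f}$, and take $D=\eta_0^{-C}|d_0|$. The function $\varphi_1$ obeys the same bounds as a polynomial, and $\Box\varphi_1$ cancels from the equation for $\dot U$, so that $\dot e_P=-\Box\dot P$. Hence all the error estimates persist, including $|P'|\lesssim D+\delta_0N$. Only the main terms of \eqref{eq:aODE} and \eqref{eq:XODE} change.

In \eqref{eq:aODE} there is an additional term $\Phi(t)=\int_t^1\varphi_1(t',0)\,dt'$. Evaluating at $t=10^{-3}$ shows that the constant in \eqref{eq:aODE} is $O(\eta_0\cE)$. For $t\le10^{-5}$, the function $\Phi$ is a combination of $1,\dots,t^{q-1}$, whose coefficients determine the components of $d$ of type (i). For small $T$, the fact $(*)$ shows that these components are $O(\cE)$. So \eqref{eq:step1} persists, and with it Steps 2--4.

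In \eqref{eq:XODE} we must add to $\Xi$ the solution of $\Xi_1''=4\pi\sqrt3\,a_*\nabla\varphi_1(t,0)$ which vanishes for $t\ge10^{-4}$. Evaluating at two times in $[6\cdot10^{-4},10^{-3}]$ shows that the coefficients of $\Xi$ are $O(\eta_0^2\cE)$. The coefficients of $\Xi_1$ near $t=0$ determine the components of $d$ of type (ii). By $(*)$ these are $O(\cE)$ as well. Thus we obtain as before
\[
|d|\le N\lesssim\eta_0^{-C}|d_0|+T^{-\gamma'}|C_T'f|,
\]
and the last term tends to zero as $T\to0$.

For $t\ge10^{-4}$ only the source $d_0S_0$ acts. Since $\langle Z_4,\phi_d\rangle=1$, it excites the growing mode. If $d_0\ne0$, the hypothesis of Lemma~\ref{lem:cone} holds with strict inequality at $t_1=t_*-L\mu_*$, and $|b_w(t_1)|\gtrsim|d_0|$. By that lemma and \eqref{eq:energy}, $N\gtrsim e^{c/\eta_0^2}|d_0|$. For small $\eta_0$ this forces $d_0=0$, and then $d=0$.
\end{proof}

We denote by $f_d\in\cH^{s_1}$ the data produced by $(d_0,d)=(1,0)$, and we keep the time $t_1$ from the last proof.

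\begin{lem}\label{lem:lip}
There are $r,T_0,C_1>0$ and a space $\cG\subset C_c^\infty\times C_c^\infty$ of dimension $m(q)$ with the following property. Let $T\le T_0$, and let $f,\tilde f\in\cH^{s_1}$ and $d,\tilde d\in\cG$ have norm at most $r$. If $u=u^{f+d}$ and $\tilde u=u^{\tilde f+\tilde d}$ are $T$-admissible, then
\[
\|d-\tilde d\|\le C_1\big(\|f-\tilde f\|_{\cH^{s_1}}+T^{-\gamma}|C_T(u)-C_T(\tilde u)|\big).
\]
\end{lem}

\begin{proof}
First let $\cG$ be as in Lemma~\ref{lem:modes}. If the claim fails, there are counterexamples with $r_n,T_n\to0$ and $C_1=n$. Divide the differences by $\|d_n-\tilde d_n\|$. Along a subsequence, the normalised differences of the data converge to a unit vector $d\in\cG$. By Theorem~\ref{thm:tech} and \eqref{eq:obs}, the normalised differences of $C_T$ are $O(T^\gamma)$, uniformly for $T\ge T_n$. For fixed $T$ they converge to $C_T'd$. This contradicts Lemma~\ref{lem:modes}.

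The inequality is stable under small perturbations of $\cG$, since the error can be placed in $f-\tilde f$ and absorbed. By density we may take $\cG$ smooth and compactly supported.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:sharp}}\label{sec:end}

Let $\delta\le\delta_0^2$ and $q=\lceil p\rceil$, and take $\cG$ from Lemma~\ref{lem:lip} with $\gamma=-\theta$.

\medskip
\textbf{Step 1}: \emph{Construction of the graph.} Fix $T\le T_0$ and a small $f\in\cH^{s_1}$. Let $\mathcal O$ be the open set of $(\kappa,d)\in(-2,2)\times\cG$ with $\|d\|<r$ for which $u^{\kappa f+d}$ is $T$-admissible. The map
\[
\mathcal O\ni(\kappa,d)\longmapsto\big(\kappa,C_T(u^{\kappa f+d})\big)\in\R^{1+m(q)}
\]
is continuous, and it is injective by Lemma~\ref{lem:lip}. By invariance of domain it is open.

Consider the set of $\kappa\in[0,1]$ for which $(\kappa,C_T(u_\nu))$ lies in the range. It is open and contains $0$. For such $\kappa$, Lemma~\ref{lem:lip} and Theorem~\ref{thm:tech} with $\gamma=0$ give
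\begin{equation}\label{eq:apriori}
\|d\|+N_0(u^{\kappa f+d},u_\nu)\le C\|f\|_{\cH^{s_1}},
\end{equation}
with $C$ independent of $T$. For small $f$, this bound and the local theory show that the set is also closed.

Taking $\kappa=1$, we obtain $\Gamma_T(f)\in\cG$ with $C_T(u^{f+\Gamma_T(f)})=C_T(u_\nu)$. By Lemma~\ref{lem:lip}, the maps $\Gamma_T$ are uniformly Lipschitz on a fixed ball, and they vanish at $0$. Along a sequence $T\to0$ they converge pointwise to a Lipschitz map $\Gamma$. By \eqref{eq:apriori} and \eqref{eq:energy}, we have $f+\Gamma(f)\in\Sigma_\delta$ for small $f$. We restrict $\Gamma$ to $\cG^\perp\subset\cH^s$.

If $p\notin\mathbb Z$, Theorem~\ref{thm:tech} also applies with $\gamma=\theta$. Together with \eqref{eq:energy} and Lemma~\ref{lem:back}, this gives \eqref{eq:conv}. If $p\in\mathbb Z$, we repeat the construction with $(q,\gamma)=(p+1,\theta)$ throughout. This gives the graph of co-dimension $m(p+1)$ on which \eqref{eq:conv} holds.

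\medskip
\textbf{Step 2}: \emph{The graph contains all of $\Sigma_\delta$ near $0$.} Let $f\in\Sigma_\delta$ be small in $\cH^{s_1}$. We do not yet know that $u^f$ is admissible, so we approximate it by admissible solutions.

Fix a small $T_1\le T_0$. Let $\mathcal T$ be the set of $T\le T_1$ for which there is $\kappa$, in a fixed small interval about $0$, such that
\[
\tilde u=u^{f+\kappa f_d}\ \text{ is $T$-admissible},\qquad\ell_T(\tilde u)=\ell_T(u_\nu).
\]
By smooth dependence on $[t_1,t_0]$, the difference of the solutions belonging to two distinct small values of $\kappa$ satisfies the hypothesis of Lemma~\ref{lem:cone} at time $t_1$. So $\ell_T$ is injective in $\kappa$ among admissible solutions, and $\mathcal T$ is open by invariance of domain. If $f$ is small, the implicit function theorem and Lemma~\ref{lem:cone} give $T_1\in\mathcal T$.

Let $T\in\mathcal T$. Since $\phi_d$ is orthogonal to $e_0,\dots,e_3$, admissibility gives $|b_{\tilde u-u_\nu}|\lesssim\delta_0^2$. Also $|b_{u^f-u_\nu}|\lesssim\delta\le\delta_0^2$. Apply Lemma~\ref{lem:cone} to $\tilde u-u^f$, which vanishes if $\kappa=0$. We obtain
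\begin{equation}\label{eq:shadow}
|\kappa|\le C(\eta_0)e^{-cT^{-\nu}},\qquad|\tilde z(t)|\lesssim\|\tilde u-u_\nu\|_t\lesssim\delta_0^2\quad(T\le t\le t_1).
\end{equation}
Hence $|C_T(\tilde u)-C_T(u_\nu)|\lesssim\delta_0^2$. If $T_1$ and $f$ are small, Theorem~\ref{thm:tech} now gives $N_0(\tilde u,u_\nu)\le\frac12\delta_0$, and $\kappa$ stays well inside its interval. Thus $\mathcal T$ is closed, and $\mathcal T=(0,T_1]$.

Write $f=f^\perp+d$ with $f^\perp\in\cG^\perp$ and $d\in\cG$. Compare $\tilde u$ with $u^{f^\perp+\Gamma_T(f^\perp)}$ by Lemma~\ref{lem:lip}. This gives
\[
\|d-\Gamma_T(f^\perp)\|\le C\big(|\kappa|+T^\theta\big)\longrightarrow0\qquad(T\to0).
\]
Hence $d=\Gamma(f^\perp)$.

For radial data $\beta$ and $\nabla P(t,0)$ vanish. We then omit the values of $\beta$ from $C_T$ and the functions of type (ii) from Lemma~\ref{lem:modes}, and the same proof gives co-dimension $1+q$. This completes the proof of Theorem~\ref{thm:main}.

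\medskip
\textbf{Step 3}: \emph{Proof of Theorem~\ref{thm:sharp}.} Choose $G\in C_c^\infty(1,2)$ with $G(\frac32)=1$. Let $\sigma_n\to0$, and let $c_1>0$ be a small constant independent of $\delta_0$. Let $f_n$ be the data at $t_0$ of the free wave
\[
\varphi_n=\frac{G_n(t+|x|)-G_n(t-|x|)}{|x|},\qquad G_n=c_1\delta_0\eta_0\sigma_n^p\,G(\cdot/\sigma_n).
\]
Then $\|f_n\|_{\cH^{s'}}=O(\sigma_n^{1+\frac\nu2-s'})$ for $s'\ge1$. Since $\rho<\frac\nu2$, we have $\|\varphi_n\|_{[\cX]}\lesssim c_1\delta_0\eta$ on every slab.

Suppose that $f_n+f\in\Sigma_\delta$, with $n$ large and $f$ small in $\cH^s$. In the proof of Theorem~\ref{thm:tech}, regularity of the data beyond $\cH^{s_0}$ was used only in part (3) of the proof of Lemma~\ref{lem:far}. There we may include $\varphi_n$ in $g$. So the theorem applies to the pair $(u^{f_n+f+\kappa f_d},u_\nu)$ with $\gamma=0$ and
\[
D\lesssim c_1\delta_0+D',\qquad D'=C(\eta_0)\big(\|f_n\|_{\cH^{s_0}}+\|f\|_{\cH^s}+|\kappa|\big)\le\delta_0^2.
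\]
For small $c_1$ the continuation argument of Step~2 is unchanged. For every small $T$ it gives a $T$-admissible solution $\tilde u$ satisfying \eqref{eq:shadow}.

Now integrate \eqref{eq:apair} over $[1,\frac32]$ on the slab $\sigma_n$, this time keeping $\varphi_n$ as an explicit term. By $(*)$ and $q-1<p$, the contribution of $P'(t,0)$ tends to zero as $T\to0$, for fixed $n$. Since $\varphi_n(t,0)=2G_n'(t)$, we obtain
\[
\sqrt3\,\big|\dot a(\tfrac32)-\dot a(1)\big|=\big(2c_1\delta_0+O(\delta_0^2)\big)\eta.
\]
But $|\dot a|\lesssim\delta_0^2\eta$ by \eqref{eq:shadow}. For small $\delta_0$ this is a contradiction.\qed

\end{document}
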